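# A Nash-Williams–Tutte theorem for vertex connectivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $k$-connected graph of maximum degree $\Delta$ contains $\Omega(k/\log\Delta)$ spanning trees that share no edge and no internal vertex. Each tree can be taken to have diameter $O(n/\delta)$ and $O((n/\delta)\log\delta)$ internal vertices, where $n$ is the number of vertices and $\delta$ is the minimum degree. All three bounds are optimal up to constants. In particular, the graph has $\Omega(k/\log\Delta)$ disjoint connected dominating sets. The best previous bound was $\Omega(k/\log^2 n)$, and it was open whether $\Omega(k/\log n)$ holds. The main tool is a sampling theorem for hypergraph connectivity that does not depend on the size of the hypergraph.

## 1. Introduction

By the theorem of Nash-Williams and Tutte [19], a $2k$-edge-connected graph has $k$ edge-disjoint spanning trees. Lee, Lin, Tsai and Wu [16] recently showed that in a simple graph these trees can all have diameter $O(n/\delta)$ and $O((n/\delta)\log(\delta+1))$ internal vertices. This gives short routes that survive edge failures. We prove the corresponding theorem for vertex failures, where even the right number of trees was unknown.

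Spanning trees are *completely independent* if they are edge-disjoint and every vertex is internal in at most one of them. Their paths between any two vertices are then internally disjoint. Their sets of internal vertices are disjoint *connected dominating sets* (CDSs).

### Previous results

- Censor-Hillel, Ghaffari and Kuhn [2] proposed disjoint CDSs as the vertex analogue of the Nash-Williams–Tutte theorem. In every $k$-connected $n$-vertex graph they found $\Omega(k/\log^5n)$ disjoint CDSs and a *fractional* packing of value $\Omega(k/\log n)$. For large $n$ and $k\le n/4$, they gave examples with only $O(1+k/\log n)$ disjoint CDSs.
- Censor-Hillel, Ghaffari, Giakkoupis, Haeupler and Kuhn [3] improved the integral bound to $\Omega(k/\log^2n)$. This is the best previous general bound.
- Draganić and Krivelevich [7] found $(1-o(1))d/\log d$ disjoint CDSs in $d$-regular pseudorandom graphs. They asked whether $\Omega(k/\log n)$ holds for all $k$-connected graphs.
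- Hasunuma conjectured that $2t$-connectivity gives $t$ completely independent spanning trees. Péterfalvi [20] showed that no fixed connectivity guarantees even two.
- Zehavi and Itai [22] conjectured that a $k$-connected graph has, for any root, $k$ spanning trees whose paths from each vertex to the root are internally disjoint. This is known for $k\le4$ [6] and approximately for random graphs [14]. The best general bound was again $\Omega(k/\log^2 n)$; see [7, 14].

### New results

Logarithms are natural unless a base is shown.

**Theorem 1.** *There is an absolute constant $c>0$ with the following property. Let $G$ be a $k$-connected simple graph with $n$ vertices, minimum degree $\delta$ and maximum degree $\Delta\ge2$. Then $G$ has $\lfloor ck/\log\Delta\rfloor$ completely independent spanning trees, each with diameter $O(n/\delta)$ and $O((n/\delta)\log\delta)$ internal vertices.*

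*Moreover, $\lfloor ck/\log n\rfloor$ such trees can be found in randomized polynomial time.*

The number of trees is optimal up to a constant factor, by the examples of [2]. It is optimal even among $k$-regular graphs, since a random $k$-regular graph is $k$-connected and all its dominating sets have $\Omega((n/k)\log k)$ vertices (see [7]). The same graphs show that the internal-vertex bound is optimal. Powers of cycles show that the diameter bound is optimal.

Theorem 1 has the following consequences.

1. **Connected dominating sets.** Every $k$-connected graph can be partitioned into $\Omega(k/\log\Delta)$ CDSs. This closes the gap left in [2, 3] and answers the question of [7] in a stronger form. Up to the constant, it also extends the theorem of [7] from pseudorandom graphs to all $d$-connected $d$-regular graphs.
2. **Independent trees.** The Zehavi–Itai conjecture holds up to a factor $O(\log\Delta)$. For $k$-connected $k$-regular graphs this gives $\Omega(k/\log k)$ trees, regardless of $n$. We do not prove the conjecture itself.
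3. **Removable paths.** Lovász conjectured that in a sufficiently connected graph, any two vertices are joined by a path whose deletion leaves an $s$-connected graph. This conclusion holds whenever $ck/\log\Delta\ge s+4$. Indeed, route the path through one CDS. At least $s+1$ other CDSs avoid it, and they make the remaining graph $s$-connected.

### Method

As in [2], we first choose disjoint dominating sets and then connect each of them. We connect them by stars, whose centres are assigned by sampling and whose leaves are assigned by matroid intersection. This avoids the second logarithm in [3].

To replace $\log n$ by $\log\Delta$, we prove a sampling theorem (Theorem 2). Connectivity is a global property, so the local lemma does not apply directly. We show that *small* cuts have local certificates, and we repair the remaining cuts by an exchange argument. Related dimension-free results for matrices of higher rank are due to Kathuria [15]; our proof uses no Kadison–Singer-type theorem.

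### Standard tools

Besides the Nash-Williams–Tutte theorem and Chernoff bounds, we use the following.

**Local lemma** (a case of the asymmetric form [18]). Suppose each of finitely many events is determined by a specified nonempty set of at most $s$ independent variables, called its *support*. Suppose that for each variable, the events whose supports contain it have total probability at most $1/(4s)$. Then some assignment avoids all the events.

**Matroid intersection** (Edmonds [8]). Let $x$ be a convex combination of bases of a matroid. If the ground set is partitioned into classes of $x$-weight at most $1$, then some base has at most one element in each class.

**Mader's cycle theorem** [17]. Call an edge of a $k$-connected graph *critical* if deleting it destroys $k$-connectivity. Every cycle of critical edges contains a vertex of degree $k$.

**Reduction lemma** (Hind and Oellermann [13], in iterated form; see [4, 5]). Suppose that some pairwise nonadjacent vertices of a graph are called terminals, and that no two terminals can be separated by deleting fewer than $\kappa$ nonterminals. Then the nonterminals can be partitioned into connected sets so that, for every split of the terminals into two nonempty sides, at least $\kappa$ of the sets have neighbours on both sides.

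## 2. A sampling theorem for hypergraphs

Hypergraphs are finite and may have repeated hyperedges. We call their vertices *nodes*. A *cut* is a split of the nodes into two nonempty sides, and a hyperedge *crosses* it if it meets both sides. A hypergraph is *$\kappa$-edge-connected* if at least $\kappa$ hyperedges cross every cut.

A *$D$-bounded system*, where $D\ge4$, consists of the following.

- Finitely many independent random variables, each taking finitely many values.
- A finite list of hypergraphs. Each hyperedge $h$ is *owned* by one variable, whose value determines whether $h$ is *present*. We write $p_h$ for the probability that $h$ is present. The hyperedges owned by any one variable have total size at most $D$, summed over the whole list.
- A possibly empty family of *side events*. Each has a support of at most $D$ variables, and each variable lies in at most $D$ supports.

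The system is *simple* if each variable owns at most one hyperedge of each hypergraph. The *mean* of a cut is the sum of $p_h$ over the hyperedges crossing it. An assignment is *nearly safe* if there is an assignment that avoids all side events and differs from it in at most one variable of each support.

We may always adjoin independent auxiliary randomness to each variable.

**Theorem 2.** *There is an absolute constant $C\ge2$ with the following property. Consider a $D$-bounded system in which each variable owns at most two hyperedges of each hypergraph, and let $\kappa\ge C\log D$. Suppose that every cut has mean at least $\kappa$ and every side event has probability at most $e^{-\kappa}$. Then there is a nearly safe assignment in which every cut is crossed by at least $\kappa/C$ present hyperedges.*

For example, colour the hyperedges of a $k$-edge-connected hypergraph at random, and take one copy of the hypergraph for each colour. If hyperedges have size at most $r$, Theorem 2 gives $\Omega(k/\log(kr))$ disjoint connected spanning subhypergraphs. The classical bounds are $\lfloor k/r\rfloor$ [10] and $\Omega(k/\log n)$ for $n$ nodes [5].

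### 2.1 Strength and decomposition

For a partition $\mathcal P$ of the nodes, let $|h/\mathcal P|$ be the number of parts that $h$ meets. A hypergraph with weights $w_h$ has *strength $s$* if
$$\sum_h w_h(|h/\mathcal P|-1)\ge s(|\mathcal P|-1)\qquad\text{for every partition }\mathcal P.$$
Strength $s$ implies that every cut has weight at least $s$. Conversely, if every cut has weight at least $2s$, then the hypergraph has strength $s$. To see this, sum the cut weights of the parts and use $q\le2(q-1)$ for $q\ge2$.

If $\mathcal Q$ is a family of disjoint node sets, the *trace* of $h$ on $\mathcal Q$ is the set of members of $\mathcal Q$ that $h$ meets. We ignore traces of size less than two. A trace inherits the weight, owner and presence of $h$.

**Lemma 3.** *Let a weighted hypergraph have strength $2s>0$, and colour its hyperedges red and blue. Starting from the partition into singletons, one can repeatedly merge a family $\mathcal Q$ of parts, until one part remains, so that at each step the traces of one colour form a hypergraph of strength $s$ on $\mathcal Q$. Call these hypergraphs the red and blue pieces. They have two properties.*

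*(a) The traces $h'$ of a hyperedge $h$ in all pieces satisfy $\sum(|h'|-1)\le|h|$, and hence $\sum|h'|\le2|h|$.*

*(b) If the traces of a set of hyperedges cross every cut of every piece at least $\lambda$ times, then the set crosses every cut of the original hypergraph at least $\lambda$ times.*

*Proof.* Let $\mathcal P$ be the current partition. For one colour and $\mathcal Q\subseteq\mathcal P$, let $e(\mathcal Q)$ be the sum of $w_{h'}(|h'|-1)$ over the traces $h'$ of that colour on $\mathcal Q$. For at least one colour, $e(\mathcal P)\ge s(|\mathcal P|-1)$. For that colour, choose a minimal $\mathcal Q$ with $|\mathcal Q|\ge2$ and $e(\mathcal Q)\ge s(|\mathcal Q|-1)$.

For any partition $\mathcal Q_1,\dots,\mathcal Q_q$ of $\mathcal Q$ with $q\ge2$, minimality gives
$$e(\mathcal Q)-\sum_j e(\mathcal Q_j)\ge s(q-1).$$
This is the strength inequality, so we may merge $\mathcal Q$.

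A merge in which $h$ has trace $h'$ reduces the number of parts met by $h$ by $|h'|-1$. This proves (a). For (b), fix a cut and consider the first merge that creates a part meeting both sides. The cut induces a cut of that piece, and every trace crossing it comes from a hyperedge crossing the original cut. ∎

### 2.2 Representing hyperedges by matrices

The next lemma is a scaling result in the spirit of Forster's theorem [9].

**Lemma 4.** *Let a hypergraph with at least two nodes and positive weights $w_h$ have strength $s>0$. There are positive semidefinite operators $A_h$ on a Euclidean space such that*
$$\sum_h w_hA_h=I,\qquad A_h\preceq\frac2sI,\qquad \operatorname{rank}A_h\le|h|.$$
*Moreover, for every cut there is a vector $z\ne0$ with $A_hz=0$ for all $h$ not crossing the cut.*

*Proof.* Let $U$ be the space of real vectors indexed by the nodes with coordinate sum zero. Let $U_h$ be the subspace supported on $h$. The hypergraph is connected, so these subspaces span $U$. For a positive definite quadratic form $Q$ on $U$, put
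$$\Phi(Q)(\mu)=\min\Big\{\sum_h Q(a_h)/w_h:\ a_h\in U_h,\ \sum_h a_h=\mu\Big\}.$$
Use $Q$ as the inner product, let $P_h$ be the orthogonal projection onto $U_h$, and put $M=\sum_h w_hP_h$. By Cauchy–Schwarz, the minimum is attained at $a_h=w_hP_hM^{-1}\mu$ and equals $\langle\mu,M^{-1}\mu\rangle$. In particular, $\Phi(Q)$ is a quadratic form depending continuously on $Q$. It is monotone in $Q$ by definition.

It suffices to find $Q$ with $\Phi(Q)\preceq(2/s)Q$. Then $M^{-1}\preceq(2/s)I$, and the operators $A_h=M^{-1/2}P_hM^{-1/2}$ have the three displayed properties. For a cut with side $X$, let $z_0$ represent the nonzero functional $\mu\mapsto\sum_{x\in X}\mu_x$. This functional vanishes on $U_h$ if $h$ does not cross the cut, so $z=M^{1/2}z_0$ works.

Suppose that no such $Q$ exists. Let $Q_0$ be the standard form on $U$, and take matrix traces relative to it. For $\varepsilon>0$, consider the map
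$$Q\longmapsto\frac{\Phi(Q)+\varepsilon Q_0}{\operatorname{tr}(\Phi(Q)+\varepsilon Q_0)}.$$
It preserves the compact convex set $\{Q:\operatorname{tr}Q=1,\ Q\succeq\eta Q_0\}$, where $\eta=\varepsilon/\operatorname{tr}(\Phi(Q_0)+\varepsilon Q_0)$. Brouwer's theorem gives a positive definite $Q_\varepsilon$ of trace one with
$$\Phi(Q_\varepsilon)+\varepsilon Q_0=\lambda_\varepsilon Q_\varepsilon.$$
By assumption, $\lambda_\varepsilon>2/s$. Any limit point $Q$ as $\varepsilon\to0$ is therefore a nonzero positive semidefinite form satisfying
$$\sum_h Q(a_h)/w_h\ge\frac2s\,Q\Big(\sum_h a_h\Big)\qquad\text{for all }a_h\in U_h.\tag{1}$$

Let $\bar U=U/\ker Q$, with the inner product given by $Q$, and let $r=\dim\bar U\ge1$. Let $\bar U_h$ be the image of $U_h$. Fix a node $o$, and let $\pi(x)$ be the image of $\mathbf 1_x-\mathbf 1_o$. Choose nodes $x_1,\dots,x_r$ whose images form a basis. Partition the nodes $x$ according to the least $i\ge0$ for which $\pi(x)$ lies in the span of $\pi(x_1),\dots,\pi(x_i)$.

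This partition $\mathcal P$ has $r+1$ parts, and $\dim\bar U_h\ge|h/\mathcal P|-1$. Indeed, take one node of $h$ from each part it meets. The differences between their images and the image of the lowest one are linearly independent. Hence $\sum_h w_h\dim\bar U_h\ge sr$.

Let $\bar P_h$ be the orthogonal projection onto $\bar U_h$. The operator $\sum_h w_h\bar P_h$ has trace at least $sr$, so it has a unit eigenvector $y$ with eigenvalue $\lambda\ge s$. Apply (1) to lifts $a_h\in U_h$ of $w_h\bar P_hy$. This gives $\lambda\ge2\lambda^2/s$, a contradiction. ∎

### 2.3 Small cuts

**Lemma 5.** *There is an absolute constant $C_0\ge50$ with the following property. Suppose that in a simple $D$-bounded system every cut has mean at least $C_0\log D$ and every side event has probability at most $D^{-C_0}$. Then there is an assignment avoiding all side events in which every cut crossed by at most $D^3$ hyperedges is crossed by a present hyperedge.*

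The proof uses a truncated form of Gross's golfing scheme [11]. Truncation makes each run read few variables, so that the local lemma applies.

*Proof.* Discard hyperedges with $p_h=0$ and hypergraphs with one node. Put
$$m=\lceil\log_2D\rceil,\qquad\tau=D^{-10},\qquad\gamma=2^{-80},\qquad\theta=\gamma/41.$$
Then $m+1\le D$, $m\le3\log D$ and $\gamma^m\le\tau^8$.

Let $w_h=p_h/m$. Enlarge the owner of $h$ so that it determines independent Bernoulli$(w_h)$ bits $\xi_{h,1},\dots,\xi_{h,m}$ that are all zero unless $h$ is present. This coupling is possible because such bits are not all zero with probability at most $mw_h=p_h$. Since the system is simple, all the bits belonging to one hypergraph are independent.

Each hypergraph has strength $C_0/6$ with the weights $w_h$. For large $C_0$, Lemma 4 gives operators $A_h\preceq\theta I$. Write each $w_hA_h$ as a sum of at most $|h|$ terms $gg^{\mathsf T}$, and call these vectors $g$ *seeds*. The seeds of one hypergraph satisfy $\sum_g gg^{\mathsf T}=I$, so $\|g\|\le1$.

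**The runs.** For each seed $g$, define a *run* starting at $\rho_0=g$. At time $j<m$, call a hyperedge $h$ of its hypergraph *active* if $w_h\langle\rho_j,A_h\rho_j\rangle\ge\tau$. Read the bits $\xi_{h,j+1}$ of the active hyperedges, and set
$$\rho_{j+1}=\sum_{h\text{ active}}(w_h-\xi_{h,j+1})A_h\rho_j.$$
The run stops and *fails* as soon as $\|\rho_j\|^2>\tau^{-3}$. It also fails if $\|\rho_m\|^2>\tau$.

**It suffices that no run fails.** Suppose that no run fails, but some cut is crossed by at most $D^3$ hyperedges, none of them present. Take $z$ from Lemma 4, scaled so that $\max_g|\langle z,g\rangle|=1$. Then $w_h\langle z,A_hz\rangle\le D$ for all $h$, and so $\|z\|^2\le D^4$.

Follow the run of a seed attaining the maximum. If $\xi_{h,j+1}=1$, then $h$ is present, so $A_hz=0$. Using $\sum_h w_hA_h=I$, we get
$$|\langle z,\rho_j-\rho_{j+1}\rangle|=\Big|\sum_{h\text{ inactive}}w_h\langle z,A_h\rho_j\rangle\Big|\le D^3\sqrt{D\tau}.$$
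Here only crossing hyperedges contribute, and each term is bounded by Cauchy–Schwarz. Also $|\langle z,\rho_m\rangle|\le D^2\sqrt\tau$. Summing gives
$$1\le(m+1)D^3\sqrt{D\tau}\le D^{-1/2},$$
a contradiction.

**Moment estimates.** For these estimates, continue the recursion to time $m$ even after a failure. Define the order-preserving linear map
$$\mathcal T(B)=\sum_h w_hA_hBA_h.$$
It satisfies $\mathcal T(I)\preceq\theta I$.

Condition on the bits of the first $j$ rounds, and write $\rho=\rho_j$ and $\rho'=\rho_{j+1}$. Then $\rho'=\sum_h Y_h$ is a sum of independent mean-zero vectors with
$$\|Y_h\|\le\theta\|\rho\|,\qquad\sum_h\mathbb E\|Y_h\|^2\le\theta\|\rho\|^2,\qquad\sum_h\mathbb E\,Y_hY_h^{\mathsf T}\preceq\mathcal T(\rho\rho^{\mathsf T}).$$
We claim that
$$\mathbb E\|\rho'\|^4\le\gamma\|\rho\|^4,\qquad\mathbb E\big[\|\rho'\|^4\rho'\rho'^{\mathsf T}\big]\preceq41\,\|\rho\|^4\,\mathcal T(\rho\rho^{\mathsf T}).\tag{2}$$

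Keeping the active set fixed, scale so that $\|\rho\|=1$. On expanding the products, every term in which some index occurs exactly once has expectation zero. In the first inequality, the remaining terms sum to at most $\theta+3\theta^2\le\gamma$.

For the second inequality, fix a vector $y$ and put $\sigma^2=\sum_h\mathbb E\langle y,Y_h\rangle^2$. A term of $\langle y,\rho'\rangle^2\|\rho'\|^4$ has absolute value at most
$$|\langle y,Y_{h_1}\rangle|\,|\langle y,Y_{h_2}\rangle|\prod_{i=3}^6\|Y_{h_i}\|.$$
Group the terms by which indices are equal. There are $41$ partitions of six positions into blocks of size at least two. For each partition, the sum of the expectations is at most a product with one factor per block. Since $\|Y_h\|\le1$ and $\sum_h\mathbb E\|Y_h\|^2\le1$, the factor is at most:

- $1$, if the block contains neither of the first two positions;
- $\sum_h\mathbb E\big[|\langle y,Y_h\rangle|\,\|Y_h\|\big]\le\sigma$, if it contains one of them;
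- $\sigma^2$, if it contains both.

The total is at most $41\sigma^2$, which proves (2). Summing over the seeds of one hypergraph, induction on $j$ now gives
$$\sum_g\mathbb E\big[\|\rho_j\|^4\rho_j\rho_j^{\mathsf T}\big]\preceq\gamma^jI.\tag{3}$$

**Applying the local lemma.** A *transcript* of a run lists the bits it reads and their values. For every failing transcript of every run, take the bad event that these bits have these values. Its support consists of their owners. It is nonempty, because a run that reads no bit does not fail.

At most $\|\rho_j\|^2/\tau\le\tau^{-4}$ hyperedges are active at any step before the run stops. So each support has size at most $m\tau^{-4}\le D^{41}$.

Suppose a run has not stopped at time $j<m$. By (2) and Markov's inequality, its conditional probability of failing later is at most
$$\|\rho_j\|^4\big(\tau^6+\gamma^{m-j}\tau^{-2}\big).$$
The indicator that $h$ is active is at most $w_h\langle\rho_j,A_h\rho_j\rangle/\tau$. Hence (3) gives
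$$\sum_g\Pr[\text{the run of }g\text{ reads }\xi_{h,j+1}\text{ and fails}]\le\frac{\operatorname{tr}(w_hA_h)}{\tau}\,\gamma^j\big(\tau^6+\gamma^{m-j}\tau^{-2}\big)\le2|h|\tau^5.$$

Distinct transcripts of one run are disjoint events. Sum the last bound over $j$ and over all hyperedges owned by a fixed variable. The bad events whose supports contain this variable have total probability at most $2mD\tau^5\le2D^{-48}$. The side events add at most $D^{1-C_0}\le D^{-48}$. Since $3D^{-48}\le1/(4D^{41})$, the local lemma applies. ∎

### 2.4 An exchange lemma

To repair the remaining cuts, we will change a few variables without destroying connections that are needed. The following lemma lets us do this. Its proof adapts Haxell's augmentation argument [12]; compare Aharoni and Berger [1].

Let $\psi$ be a nondecreasing supermodular set function with $\psi(\emptyset)=0$. Supermodularity means that $\psi(U+f)-\psi(U)$ is nondecreasing in $U$, for $f\notin U$. Say that $U$ *blocks* $f$ if $f\in U$ or $\psi(U+f)>\psi(U)$. If a set does not block $f$, then none of its subsets does.

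**Lemma 6.** *Consider a matroid on the ground set of $\psi$, and let $q\ge1$. Suppose that every set $U$ blocks at most $q|U|$ elements. Suppose also that whenever the rank of a set is $d$ less than the full rank, at least $2qd$ elements lie outside its span. Then some base $I$ has $\psi(I)=0$.*

*Proof.* Consider the independent sets $I$ of maximum size subject to $\psi(I)=0$, and suppose they are not bases.

A *chain* for such an $I$ is a sequence $(x_1,B_1),\dots,(x_s,B_s)$ with $s\ge0$. The $B_j$ are disjoint subsets of $I$, all nonempty except possibly the last. Writing $B_{<j}=B_1\cup\dots\cup B_{j-1}$, we require for every $j$ that:

1. $x_j\notin\operatorname{span}(I\setminus B_{<j})$;
2. the set $U_j=(I\setminus B_j)\cup\{x_1,\dots,x_{j-1}\}$ does not block $x_j$.

There are finitely many chains. Choose $I$ and a chain for which $(|B_1|,\dots,|B_s|,\infty)$ is lexicographically least.

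Suppose first that $s=0$ or $B_s\neq\emptyset$, and let $B=\bigcup_jB_j$. At least $2q(|B|+1)$ elements lie outside the span of $I\setminus B$. At most $2q|B|$ elements are blocked by $B\cup\{x_1,\dots,x_s\}$. So some $x$ is outside that span and is not blocked. Appending $(x,I\setminus B)$ gives a lexicographically smaller chain, a contradiction.

Thus $s\ge1$ and $B_s=\emptyset$. Put $x=x_s$. The set $I\cup\{x_1,\dots,x_{s-1}\}$ does not block $x$, so $\psi(I+x)=0$. By the maximality of $I$, the set $I+x$ contains a circuit. By condition 1, this circuit meets some $B_i$ with $i<s$. Take the least such $i$ and an element $y\in B_i$ of the circuit. The set $I'=I-y+x$ is independent, has the same size as $I$, and has $\psi(I')=0$.

We claim that
$$(x_1,B_1),\ \dots,\ (x_{i-1},B_{i-1}),\ (x_i,B_i-y)$$
is a chain for $I'$. Let $j\le i$. The circuit avoids $B_{<j}$, so $I'\setminus B_{<j}$ and $I\setminus B_{<j}$ have the same span. This gives condition 1.

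Since $U_j+x_j$ does not block $x$, we have $x\ne x_j$ and
$$\psi(U_j+x+x_j)=\psi(U_j+x_j)=\psi(U_j).$$
Hence $U_j+x$ does not block $x_j$. The new set in condition 2 is a subset of $U_j+x$, so that condition holds too. The new chain is lexicographically smaller, a contradiction. ∎

### 2.5 All cuts

**Lemma 7.** *Let $C_1=24C_0$. Suppose that in a simple $D$-bounded system every cut has mean at least $C_1\log D$ and every side event has probability at most $D^{-C_1}$. Then there is a nearly safe assignment in which every cut is crossed by a present hyperedge.*

*Proof.* Discard hyperedges with $p_h=0$. Give each variable an independent uniform label in $\{1,\dots,8\}$. Replace each hypergraph by eight copies, where presence in copy $i$ also requires the owner to have label $i$. The new system is $8D$-bounded and $8D\le D^3$, so Lemma 5 applies.

Put $K=(8D)^3$. We obtain an assignment of the original system that avoids the side events, and in which every cut crossed by at most $K$ hyperedges is crossed by at least eight present ones.

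In each hypergraph, take a red copy of weight $1$ of every present hyperedge, and a blue copy of weight $8/K$ of every hyperedge. Every cut has weight at least $8$, so the strength is $4$. Apply Lemma 3. With unit weights, the red pieces have strength $2$ and the blue pieces have strength $K/4$.

**A matroid of repairs.** Replace each blue trace by a star on its nodes, whose edges inherit its owner. Take the direct sum of the graphic matroids of the resulting multigraphs, over all blue pieces. By Lemma 3(a), each variable owns at most $D$ elements of this matroid.

A star meeting $r$ parts of a partition has at least $r-1$ edges between parts. So by the strength inequality, a set whose rank is $d$ less than the full rank has at least $Kd/4$ elements outside its span.

**The damage function.** Two elements *conflict* if their owners are equal or lie in the support of a common side event. For a set $U$ of elements, delete all red traces owned by the owners of members of $U$. Define
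$$\psi(U)=\sum_{\text{red pieces}}(\text{number of components}-1)\;+\;2D\cdot(\text{number of conflicting pairs in }U).$$

This function is nondecreasing and $\psi(\emptyset)=0$. To check supermodularity, compare the increments caused by $f$ at sets $U\subseteq U'$, where $f\notin U'$. The increment of the first term always lies in $[0,2D]$, by Lemma 3(a). If some member of $U'\setminus U$ has the same owner as $f$, the extra conflict therefore compensates for any decrease. Otherwise $f$ deletes the same traces in both cases, and deleting a hyperedge creates at least as many new components when fewer other hyperedges remain.

**Few elements are blocked.** Consider a red piece from which traces of total size $\sigma$ have been deleted. Call a remaining trace a *bridge* if it is the only remaining trace crossing some cut. We claim that the number $b$ of bridges is at most $\sigma$.

Start with the one-part partition and process the bridges in turn. A bridge lies inside one current part, since it crosses none of the cuts used earlier. Split that part along the cut of the bridge. Among the remaining traces, only this bridge meets an additional part. We end with $b+1$ parts, so strength $2$ gives $2b\le b+\sigma$. This proves the claim.

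A set $U$ deletes red traces of total size at most $2D|U|$, so it leaves at most $2D|U|$ bridges. At most $D(1+D^2)|U|$ elements belong to $U$ or conflict with a member of it. Since the system is simple, any other blocked element has the same owner as a bridge, and there are at most $2D^2|U|$ such elements. In total, $U$ blocks at most $4D^3|U|$ elements.

**The repair.** Since $K/4\ge8D^3$, Lemma 6 gives a base with $\psi=0$. Its elements have distinct owners, and at most one of these lies in each side support. For each element, change its owner to a value that makes the corresponding hyperedge present.

The resulting assignment is nearly safe. The chosen hyperedges connect every blue piece. The unchanged present hyperedges still connect every red piece. Lemma 3(b) completes the proof. ∎

### 2.6 Proof of Theorem 2

Take any $C\ge32C_1$. In each hypergraph, colour the hyperedges red and blue so that no variable owns two of the same colour. Apply Lemma 3 with weights $p_h$. The pieces have strength $\kappa/4$ and form a simple $2D$-bounded system. By Lemma 3(b), it suffices to prove the conclusion for the pieces.

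Let $\ell=\lfloor\kappa/C\rfloor\ge1$, and give each variable an independent uniform label in $[2\ell]=\{1,\dots,2\ell\}$. For each piece and each $\ell$-set $J\subseteq[2\ell]$, take a copy of the piece in which presence also requires the owner's label to lie in $J$.

All cuts of these copies have mean at least $\kappa/8$. The system is $D'$-bounded with $D'=2D\cdot4^\ell$, and $C_1\log D'\le\kappa/8$. Lemma 7 gives a nearly safe assignment that connects every copy.

For any cut of a piece, the labels of its present crossing hyperedges therefore meet every $\ell$-set. So there are at least $\ell+1\ge\kappa/C$ such hyperedges. ∎

## 3. Connecting a dominating set by stars

Let $G=(V,E)$ have maximum degree at most $\Delta$. Let $T\subseteq V$ contain a neighbour of every vertex. We regard the components of $G[T]$ as *nodes*. For $v\notin T$, let $N_T(v)$ be the set of nodes adjacent to $v$, and fix one node $\nu(v)\in N_T(v)$.

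A *frame* is such a set $T$ together with a rooted forest $F$ in $G-T$. Let $H,L\subseteq V$ be sets of permitted centres and leaves. The *star* of $v\in V(F)\cap H$ consists of $v$ and its children in $L$. It connects the nodes in
$$h_L(v)=N_T(v)\cup\{\nu(u):u\in L\text{ is a child of }v\}.$$
Let $\mathcal H(H,L)$ be the hypergraph with hyperedges $h_L(v)$ for $v\in V(F)\cap H$. Each hyperedge has size at most $2\Delta$, and each vertex lies in at most two stars.

**Lemma 8.** *Let $W\subseteq V\setminus T$. Suppose that $T$ lies in one component of $G[T\cup W]-S$ whenever $S\subseteq W$ and $|S|<\kappa$. Then there is a frame $(T,F)$ with $V(F)=W$ for which $\mathcal H(V,V)$ is $\kappa$-edge-connected.*

*Proof.* In $G[T\cup W]$, contract each node to a terminal and apply the reduction lemma. Let $F$ consist of a rooted spanning tree of each resulting connected set.

For any cut, at least $\kappa$ of these trees have neighbours on both sides. Consider one such tree. If one of its vertices $v$ has neighbours on both sides, then $h_V(v)$ crosses the cut. Otherwise the tree has a parent $v$ and a child $u$ with $\nu(v)$ and $\nu(u)$ on opposite sides, and again $h_V(v)$ crosses the cut. ∎

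With $C$ as in Theorem 2, put
$$b=\frac1{16C^2},\qquad a=b^4.$$

**Lemma 9.** *Let $G$ be $4$-colourable and let $a\kappa\ge\log(6\Delta)$. Suppose each vertex has two options, $0$ and $1$, each prescribing whether it belongs to $H$ and whether it belongs to $L$. Suppose that at least one option puts it in $H$, and at least one puts it in $L$. We are given:*

- *at most $e^{a\kappa}$ frames, for each of which $\mathcal H(V,V)$ is $\kappa$-edge-connected;*
- *a family of vertex sets $Y$ of size at least $\kappa$, with each vertex in at most $\Delta$ of them.*

*Then the options can be chosen so that every $\mathcal H(H,L)$ is $a\kappa$-edge-connected and every $Y$ has at least $a\kappa$ vertices with option $1$.*

*Proof.* Process the four colour classes in turn, treating undecided vertices as members of both $H$ and $L$. We show that each phase loses at most a factor $b$ in edge connectivity. Assign each $Y$ to a colour class containing at least $\kappa/4$ of its vertices.

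Let $I$ be the current class. Suppose that all the current hypergraphs are $\kappa'$-edge-connected, where $\kappa'\in\{\kappa,b\kappa,b^2\kappa,b^3\kappa\}$. Put
$$\ell=\lfloor b\kappa'\rfloor\ge1,\qquad D=6\Delta\,e^{a\kappa}4^\ell.$$
Then $\log D\le4b\kappa'$, so $C\log D\le\kappa'/(4C)$. We apply Theorem 2 to two $D$-bounded systems.

First give the vertices independent uniform labels in $[2\ell]$. For each frame and each $\ell$-set $J$, declare $h_L(v)$ present when the label of $v$ lies in $J$. Every cut has mean at least $\kappa'/2$. So we can fix the labels such that, for every frame and every $J$, the hyperedges with labels in $J$ form a $\kappa'/(2C)$-edge-connected hypergraph.

Next give the vertices of $I$ independent uniform options, and give all other vertices constant variables. For each frame and each $J$, build a hypergraph as follows. Each $v\in V(F)\cap H$ with label in $J$ contributes:

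- if $v\in I$: the hyperedge $h_L(v)$, owned by $v$ and present when $v$ stays in $H$;
- if $v\notin I$: the hyperedge $h_{L\setminus I}(v)$, owned by $v$ and always present; and, for each child $u\in I$, the hyperedge $\{\nu(v),\nu(u)\}$, owned by $u$ and present when $u$ stays in $L$.

Each variable owns at most two of these hyperedges. The hyperedges contributed by $v$ all contain $\nu(v)$, and their union is $h_L(v)$. So if $h_L(v)$ crosses a cut, one of them does. Each is present with probability at least $1/2$, so every cut has mean at least $\kappa'/(4C)$.

For each $Y$ assigned to $I$, add a hypergraph on two nodes. Each $v\in Y\cap I$ owns one edge joining them, which is present under option $1$. The only cut has mean at least $\kappa/8\ge\kappa'/(4C)$.

Apply Theorem 2. Each assigned $Y$ gets at least $\kappa'/(4C^2)\ge a\kappa$ vertices with option $1$.

If $v$ contributes a present hyperedge, then $v$ stays in $H$. That hyperedge is contained in the updated $h_L(v)$; for $v\in I$ this holds because $v$ has no child in $I$. Hence, for every cut, the labels of the updated crossing hyperedges meet every $\ell$-set $J$. So at least $\ell+1\ge b\kappa'$ of them cross the cut.

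After four phases, the edge connectivity is at least $b^4\kappa=a\kappa$. ∎

## 4. Proof of Theorem 1: existence

Let $t=\lfloor ck/\log\Delta\rfloor$, and assume $t\ge1$. We take $c$ sufficiently small in terms of $a$ and $C$. Then $k/t$, and hence also $k$ and $\delta/t$, exceeds any required constant multiple of $\log\Delta$. Also $t\le k\le\Delta$.

### Step 0. Make the graph 4-colourable

Split $V$ into two sides so that every vertex has at least half of its neighbours on the other side. Let $k_0=\lceil k/2\rceil-1$. Delete edges inside the sides for as long as the graph remains $k_0$-connected.

The remaining edges inside the sides are critical, and every degree exceeds $k_0$. By Mader's theorem these edges form a forest. So the resulting spanning subgraph is $4$-colourable.

Replace $G$ by this subgraph, $k$ by $k_0$, and $\delta$ by $\lceil\delta/2\rceil$. Now $G$ is $k$-connected, its degrees lie between $\delta\ge k$ and $\Delta$, and $t\le3ck/\log\Delta$.

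### Step 1. Reserve vertices for domination

Put $\ell=\lfloor ak/20\rfloor$. We find a partition $V=R\cup W$ with two properties.

- **(R)** Every vertex has at least $a\delta/8$ neighbours in $R$.
- **(W)** For every $S\subseteq W$ with $|S|\le\ell$, the set $W\setminus S$ is connected and contains a neighbour of every vertex.

Independently leave each vertex unlabelled with probability $1/2$, and otherwise give it a uniform label in $[2\ell]$. For an $\ell$-set $J$, let $T_J$ be the set of vertices with labels in $J$.

Call a vertex *bad* if it has fewer than $\delta/4$ unlabelled neighbours, or has no neighbour in some $T_J$. This has probability at most
$$e^{-\delta/16}+4^\ell(3/4)^k\le\frac1{4\Delta^2}.$$
By the local lemma, we can fix a labelling with no bad vertex.

Put $\kappa=\lfloor k/4\rfloor\ge k/5$. For each $J$, Lemma 8 gives a frame $(T_J,F_J)$ with $V(F_J)=V\setminus T_J$ for which $\mathcal H(V,V)$ is $\kappa$-edge-connected. There are at most $4^\ell\le e^{a\kappa}$ frames. For each vertex, choose $\lfloor\delta/(4\kappa)\rfloor\ge\delta/(8\kappa)$ disjoint sets $Y$, each consisting of $\kappa$ unlabelled neighbours.

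Apply Lemma 9 with the following options. A labelled vertex belongs to both $H$ and $L$ under either option. An unlabelled vertex belongs to both under option $0$, and to neither under option $1$. Let $W=H=L$ and $R=V\setminus W$. The conclusion for the sets $Y$ gives (R).

For (W), choose $J$ avoiding all labels on $S$. Then $T_J\subseteq W\setminus S$. The set $S$ meets at most $2\ell<a\kappa$ stars of this frame. The other stars lie in $W\setminus S$ and still connect all the nodes of $T_J$. Since every vertex has a neighbour in $T_J$, property (W) follows.

### Step 2. Choose the dominating sets and their frames

Split $R$ uniformly at random into $4t$ sets. By (R), the Chernoff bound and the local lemma, we can arrange that every vertex has at least
$$d=\frac{a\delta}{64t}$$
neighbours in each set. Pair the sets and keep the $t$ pairs of smallest total size. Write their unions as
$$T_i=T_i^0\cup T_i^1\qquad(i\in[t]).$$
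Then $|T_i|\le n/t$.

By (W) and Lemma 8, there are frames $(T_i,F_i)$ with $V(F_i)=W$ whose hypergraphs $\mathcal H_i(V,V)$ are $\ell$-edge-connected.

Apply Lemma 9 with $\ell$ in place of $\kappa$, noting that $t\le6\Delta\le e^{a\ell}$. This time, option $0$ means "in $H$ only" and option $1$ means "in $L$ only". Restricting to $W$, we obtain a partition $W=H\cup L$ such that every $\mathcal H_i(H,L)$ is $a\ell$-edge-connected.

### Step 3. Distribute the centres

Give each $v\in H$ an independent uniform colour in $[t]$. Its hyperedge in $\mathcal H_i(H,L)$ is present when its colour is $i$. Every cut has mean at least $\kappa_1=a\ell/t$. Put $\lambda=\lfloor\kappa_1/(2C)\rfloor$.

Say that $i$ *requests* $u\in L$ if $u$ has a parent in $F_i$, and this parent lies in $H$ and has colour $i$. Any $\lambda$ specified indices all request $u$ with probability at most $t^{-\lambda}$, since the probability is zero if two of the parents coincide.

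For each $u$ that can be requested, take the side event that $u$ receives at least $\lambda$ requests. Its probability is at most
$$\binom t\lambda t^{-\lambda}\le\frac1{\lambda!}\le e^{-\kappa_1},$$
where the last inequality holds because $\kappa_1$ is sufficiently large in terms of $C$. Its support consists of neighbours of $u$.

The system is $2\Delta^2$-bounded, so Theorem 2 applies. Changing one colour adds at most one request at $u$. We therefore obtain colour classes $H_1,\dots,H_t$ such that:

- every $\mathcal H_i(H_i,L)$ is $2\lambda$-edge-connected;
- every $u\in L$ receives at most $\lambda$ requests.

### Step 4. Distribute the leaves

Define a multigraph $\Gamma_i$ whose vertices are the components of $G[T_i\cup H_i]$. For each $u$ requested by $i$, add an edge $e_{i,u}$ joining the component of the parent of $u$ to the component containing $\nu(u)$, both taken in frame $i$.

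Every component contains a node of $T_i$, so a cut of $\Gamma_i$ induces a cut of the nodes. For $v\in H_i$, all nodes of $N_{T_i}(v)$ lie in the component of $v$. So if $h_L(v)$ crosses the cut, then $e_{i,u}$ crosses it for some child $u$ of $v$. Thus $\Gamma_i$ is $2\lambda$-edge-connected, and it has $\lambda$ edge-disjoint spanning trees by the Nash-Williams–Tutte theorem.

Average these trees. This gives a convex combination of bases of the direct sum of the graphic matroids of the $\Gamma_i$, with every coordinate at most $1/\lambda$. For each fixed $u$, the edges $e_{i,u}$ have total weight at most $1$. By matroid intersection, we can choose a spanning tree of every $\Gamma_i$ so that each $u$ is used at most once in total.

Let $V_i$ consist of $T_i$, $H_i$ and the vertices $u$ used by the tree of $\Gamma_i$. The sets $V_1,\dots,V_t$ are disjoint connected dominating sets.

### Step 5. Make the trees short and edge-disjoint

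We adapt the single-tree construction described in [16, Section 1]. Note that $|T_i|/d=O(n/\delta)$.

For $e\in\{0,1\}$, there is a set $Z_i^e\subseteq T_i^e$ that contains a neighbour of every vertex of $G$ and satisfies
$$|Z_i^e|\le\frac{|T_i|\log\delta}{d}+\frac n\delta=O\Big(\frac n\delta\log\delta\Big).$$
Indeed, sample $T_i^e$ with probability $\min\{1,(\log\delta)/d\}$, and then add one neighbour for each vertex with no sampled neighbour. The expected size satisfies this bound.

Let $P$ be a maximal subset of $V_i$ whose vertices have pairwise disjoint neighbourhoods in $T_i$. Then $|P|\le|T_i|/d$, and every vertex of $V_i$ is within distance two of $P$ in $G[V_i]$. Since $G[V_i]$ is connected, joining members of $P$ at distance at most five gives a connected graph on $P$. So $G[V_i]$ contains a tree through $P$ with at most $5|P|$ vertices.

Extend this tree by breadth-first search in $G[V_i]$, keeping only the new paths that lead to $Z_i^0\cup Z_i^1$. These paths have length at most two. The resulting tree $Q_i$ has diameter $O(n/\delta)$ and $O((n/\delta)\log\delta)$ vertices.

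To form the $j$th spanning tree, attach every vertex $u$ outside $Q_j$ as a leaf. Attach it to a neighbour in:

- $Z_j^e$, if $u\in Z_i^e$ for some $i<j$;
- $Z_j^{1-e}$, if $u\in Z_i^e$ for some $i>j$;
- $Z_j^0$, otherwise.

The internal vertices of this tree lie in $Q_j$, and its diameter exceeds that of $Q_j$ by at most two. So both bounds hold, and no vertex is internal in two trees.

Finally, suppose that an edge $uv$ belongs to trees $i<j$. Every edge of tree $i$ has an end in $Q_i$, and likewise for $j$. So we may assume $u\in Q_i$ and $v\in Q_j$. In tree $i$, the leaf $v$ is attached to $u$, so $u\in Z_i^e$ for some $e$. The rule for tree $j$ then gives $v\in Z_j^e$. But then tree $i$ attaches $v$ to $Z_i^{1-e}$, a contradiction.

The trees are therefore completely independent. ∎

## 5. Proof of Theorem 1: the algorithm

We first observe that if the system in Theorem 2 has at most $D$ variables, and $C$ is large enough, then a *random* assignment satisfies the conclusion with probability at least $1-D^{-2}$.

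Pass to the pieces of strength $\kappa/4$, as in Section 2.6. They have at most $2D^2$ nodes in total. For each piece, Lemma 4 gives operators with $\sum_h p_hA_h=I$ and $A_h\preceq(8/\kappa)I$.

We use the matrix Chernoff bound [21]. If independent positive semidefinite $r\times r$ matrices have norm at most $\beta$ and expected sum $I$, then their sum is at least $I/2$ except with probability at most $re^{-1/(8\beta)}$. Thus, except with probability at most $2D^2e^{-\kappa/64}$, every piece satisfies
$$\sum_{h\text{ present}}A_h\succeq I/2.$$
Testing this on the vector $z$ of a cut shows that at least $\kappa/16$ present hyperedges cross it. There are at most $D^2$ side events, and a union bound handles them. This proves the observation.

Now run Section 4 with $n$ as the upper bound $\Delta$. Every application of Theorem 2 has at most $n$ variables and $D\ge n$, so the observation applies. The local lemma in Steps 1 and 2 can be replaced by a union bound. Hence the random choices in Steps 1–3 succeed with high probability.

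In particular, the options in Lemma 9 may be chosen uniformly at random. Step 1 then amounts to placing each vertex in $R$ independently with probability $1/4$. The exponentially many sets $J$ occur only in the analysis.

The remaining work consists of local search and connectivity tests in Step 0, the polynomial-time reduction lemma [4] for the $t$ frames in Step 2, matroid intersection in Step 4, and the construction in Step 5. In that step, each $Z_i^e$ is resampled until its size is at most twice the stated bound. All of this takes expected polynomial time. ∎

We have not optimized $c$, and we do not claim an efficient algorithm for the stronger bound $\Omega(k/\log\Delta)$.
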